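\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Multilinear multipliers and their regions of boundedness]
{Multilinear Fourier Multipliers and Their Regions of Boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the possible regions of boundedness of $m$-linear Fourier
multipliers, $m\ge2$. To each finite set $E$ of tuples $(1/p_1,\dots,1/p_m)$ we
attach an explicit polytope, which may be much larger than the convex hull of
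$E$. A multiplier that is bounded from $H^{p_1}\times\cdots\times H^{p_m}$ to
$L^p$, $1/p=\sum 1/p_j$, at the points of $E$ is bounded in the interior of this
polytope, whatever the regularity of its symbol. For $1<p_j<\infty$ the polytope
cannot be enlarged. In that range we characterize the interiors of the regions
of boundedness and the functions that occur as critical indices of regularity.
We also find all inclusions between the spaces of multipliers: boundedness for
$(p_1,\dots,p_m)$ implies boundedness for a different tuple $(q_1,\dots,q_m)$
if and only if $p_j<q_j<2$ for every $j$.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded function $\sigma$ on $\R^n$ consider the linear operator
$f\mapsto(\sigma\widehat f\,)^\vee$, and let $\M_p$ be the space of those
$\sigma$ for which it is bounded on $L^p$. H\"ormander's paper \cite{Ho}
contains results of two kinds about these spaces. The first is a sufficient
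condition in terms of Sobolev regularity, which Calder\'on and Torchinsky
\cite{CT} carried over to Hardy spaces. The second holds for all symbols:
\begin{equation}\label{linear}
\M_p=\M_{p'}\subset\M_q\subset\M_2,\qquad 1<p\le q\le2 .
\end{equation}
Thus the values $1/p\in(0,1)$ for which a multiplier is bounded form an interval
symmetric about $1/2$. There are no further inclusions, and every symmetric open
interval occurs; see Cowling and Fournier \cite{CF}.

This paper gives the multilinear counterpart of the second kind of result. Let
$m\ge2$. A bounded function $\sigma$ on $\R^{mn}$ defines the operator
\[
T_\sigma(f_1,\dots,f_m)(x)=\int_{\R^{mn}}e^{2\pi ix\cdot(\xi_1+\cdots+\xi_m)}
\sigma(\xi_1,\dots,\xi_m)\widehat{f_1}(\xi_1)\cdots\widehat{f_m}(\xi_m)\,d\xi .
\]

Results of the first kind are well developed. They begin with Coifman and Meyer
\cite{CM}, Kenig and Stein \cite{KS}, and Grafakos and Torres \cite{GT}. Tomita
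\cite{To} introduced Sobolev conditions, and Miyachi and Tomita \cite{MT} found
the sharp conditions of product type for $m=2$. Grafakos, Miyachi, Nguyen, and
Tomita \cite{GMNT} proved that the symbols with product regularity
$s_1,\dots,s_m>n/2$ are bounded from $H^{p_1}\times\cdots\times H^{p_m}$ to $L^p$
in the polytope
\begin{equation}\label{GMNT}
\sum_{k\in J}\Big(\frac{s_k}n-\frac1{p_k}\Big)>-\frac12,\qquad
\emptyset\ne J\subset\{1,\dots,m\},
\end{equation}
and that this is sharp up to the boundary. Isotropic Sobolev conditions lead to
another polytope \cite{LH}. Bilinear symbols singular along a line lead to the
restriction $p>2/3$ \cite{LT,MTT}. That restriction is sharp for the class (see
\cite{DP}), although its removal for the bilinear Hilbert transform has recently
been announced \cite{CYYZ}.

Each of these theorems finds the region of boundedness of one class of symbols.
We ask which regions are possible at all, or equivalently, which estimates for a
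multiplier follow from other estimates. Basic properties of the spaces of
multilinear multipliers are collected in \cite{Bl,Gr}. To our knowledge, the only
general implication available so far between strong type estimates for a fixed
symbol was interpolation \cite{Ja,GK1}, which yields the convex hull. We show that
more is true and that the additional conclusions can be described exactly.

We need some notation. Let $H^r$, $0<r<\infty$, be the real Hardy space, with
$H^r=L^r$ for $r>1$. Exponents are recorded by their reciprocals:
\[
\alpha=\Big(\frac1{p_1},\dots,\frac1{p_m}\Big)\in(0,\infty)^m,\qquad
\frac1p=\sum_{j=1}^m\alpha_j,\qquad \alpha_0=1-\frac1p .
\]
The letters $\beta$, $q_j$, $q$ are related in the same way. The Lebesgue range
is the cube $I=(0,1)^m$. We write $\norm{\sigma}_\alpha$ for the norm of
$T_\sigma$ from $H^{p_1}\times\cdots\times H^{p_m}$ to $L^p$, and $\M(\alpha)$ for
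the set of bounded $\sigma$ with $\norm\sigma_\alpha<\infty$. Replacing $L^p$ by
$L^{p,\infty}$ defines $\norm\sigma_{\alpha,\mathrm w}$.

For $v\in\R^m$ put $v_0=0$, $|v|=\sum|v_j|$, and
\[
\ell(\alpha,v)=\sum_{j=1}^m\Big(\frac12-\alpha_j\Big)v_j,\qquad
h(\alpha,v)=\max_{t\in\R}\sum_{j=0}^m\Big(\frac12-\alpha_j\Big)\min(v_j,t).
\]
Since
\begin{equation}\label{sum}
\sum_{j=0}^m\Big(\frac12-\alpha_j\Big)=\frac{m-1}2>0,
\end{equation}
the maximum is attained at one of $v_0,\dots,v_m$. Large values of $t$ show that
$h\ge\ell$. For a finite nonempty set $E\subset(0,\infty)^m$ define
\[
\widehat E=\Big\{\beta\in\R^m:\ \ell(\beta,v)\le\max_{\alpha\in E}h(\alpha,v)
\text{ for all }v\in\R^m\Big\}.
\]
With $\ell$ in place of $h$ this would be the convex hull of $E$. As $h$ is
piecewise linear in $v$, the set $\widehat E$ is a convex polytope containing $E$.
Testing with $v=\pm e_j$ gives
\begin{equation}\label{box}
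\min\Big(\frac12,\min_{\alpha\in E}\alpha_j\Big)\le\beta_j\le\max_{\alpha\in E}\alpha_j,
\qquad\beta\in\widehat E .
\end{equation}

Our main result is an optimal interpolation theorem for multipliers.

\begin{thm}\label{main}
Let $E\subset(0,\infty)^m$ be finite and let $\beta$ be an interior point of
$\widehat E$. Then every bounded function $\sigma$ satisfies
\begin{equation}\label{mainest}
\norm\sigma_\beta\lesssim\max_{\alpha\in E}\norm\sigma_\alpha .
\end{equation}
In the Lebesgue range the set $\widehat E$ is best possible: if $E\subset I$ and
$\beta\in I\setminus\widehat E$, then there is a continuous
$\sigma\in\bigcap_{\alpha\in E}\M(\alpha)$ with $\norm\sigma_{\beta,\mathrm w}=\infty$.
\end{thm}

It leads to the following description of the regions of boundedness.

\begin{thm}\label{regions}
A nonempty open set $\Omega\subset I$ is the interior of
$\{\alpha\in I:\sigma\in\M(\alpha)\}$ for some $\sigma$ if and only if $\Omega$
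contains the interior of $\widehat E$ for every finite $E\subset\Omega$.
\end{thm}

When $E$ is a single point we can also decide every boundary case. The result
is the multilinear form of \eqref{linear}.

\begin{thm}\label{inclusions}
Let $1<p_j,q_j<\infty$. Then $\M(\alpha)\subset\M(\beta)$ if and only if
$\alpha=\beta$ or
\begin{equation}\label{incl}
p_j<q_j<2\qquad\text{for all }j=1,\dots,m .
\end{equation}
Condition \eqref{incl} is sufficient for all $p_j>0$. There is a multiplier that
is bounded whenever $1<p_1,\dots,p_m<2$ and is unbounded from
$L^2\times\cdots\times L^2$ to $L^{2/m}$.
\end{thm}

Problems of minimal regularity are usually reduced to the growth of norms over a
sequence of nonempty sets $\Sigma_k$ of symbols. For instance, $\Sigma_k$ may
consist of symbols that oscillate at scale $2^{-k}$, or of the $k$th dyadic piece
of a Bochner--Riesz multiplier. We call
\[
\varphi(\alpha)=\limsup_{k\to\infty}\frac1k\log_2\sup_{\sigma\in\Sigma_k}\norm\sigma_\alpha
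\]
the \emph{critical index} of the sequence. Critical indices are characterized by
a strengthened form of convexity.

\begin{thm}\label{indices}
A function $\varphi:I\to\R$ is the critical index of some sequence of sets of
symbols if and only if for every $\beta\in I$ there is $v\in\R^m$ such that
\begin{equation}\label{subgrad}
\varphi(\alpha)\ge\varphi(\beta)+h(\alpha,v)-\ell(\beta,v)\qquad\text{for all }\alpha\in I .
\end{equation}
\end{thm}

\begin{rem}
Three comments may help in reading these statements.
\begin{enumerate}
\item Theorem \ref{main} goes beyond convexity in the Banach range too. Suppose a
bilinear multiplier maps $L^4\times L^{12}$ and $L^{12}\times L^4$ to $L^3$. On
the diagonal, convexity gives only $L^6\times L^6\to L^3$. Theorem \ref{main}
gives $L^r\times L^r\to L^{r/2}$ for all $4<r<6$, because
$(\frac14,\frac14)\in\widehat E$. To check this, assume by symmetry that
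$v_1\le v_2$, and use $\alpha=(\frac14,\frac1{12})$ and $t=v_2$.
\item Each inequality in \eqref{GMNT} has the form $h(\alpha,v)<c$, with
$v=-\sum_{k\in J}e_k$ and $c=\frac12+\sum_{k\in J}(\frac{s_k}n-\frac12)$.
\item The positive results hold for all $0<p_j<\infty$. We do not claim that they
are optimal when some $p_j\le1$, and we do not treat $p_j=\infty$.
\end{enumerate}
\end{rem}

The proof of \eqref{mainest} superposes random translates of the given functions.
This device is due to Stein \cite{St}. It was used for extrapolation by Tao
\cite{Ta} and in the bilinear setting by Gao and Grafakos \cite{GG}, who obtain
weak type bounds from almost everywhere convergence, with the exponents unchanged.
We combine it with the multilinear Marcinkiewicz--Zygmund inequality \cite{GM} and
optimize over the density of the translates; this is the origin of the parameter
$t$. For $m=1$, a related argument is Herz's proof \cite{He} that $\M_p\subset\M_q$.

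The main difficulty is to show that there are no other implications. For linear
multipliers duality gives one more, and one must rule out anything similar for
$m\ge2$. We do this by realizing sums of independent copies of a finite rank
operator as multipliers, for all exponents at once. Their norms are then computed
with Rosenthal's inequality \cite{Ro}. The construction uses auxiliary independent
characters to make a scalar multiplier act as a vector-valued one; lacunary
frequencies play a similar role in \cite{GK2}.

As usual, $A\lesssim B$ means $A\le CB$, and $A\approx B$ means that this holds in
both directions. The constants may depend on $m$, $n$, and the exponents.
Section \ref{prelim} collects the tools. Section \ref{proofs} derives Theorems
\ref{main}--\ref{inclusions} from two key lemmas, which are proved in Section
\ref{keys}. Section \ref{last} treats weak type estimates and proves Theorem
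\ref{indices}.

\section{Preliminaries and known results}\label{prelim}

A \emph{sign variable of density $\rho>0$} is a random variable that takes each of
the values $\pm1$ with probability $\rho/2$ and is zero otherwise. For independent
sign variables and $0<r<\infty$, Khintchine's inequality gives
\begin{equation}\label{khin}
\Big\Vert\sum d_i\xi_i\Big\Vert_r\approx
\Big\Vert\Big(\sum|d_i|^2\xi_i^2\Big)^{1/2}\Big\Vert_r .
\end{equation}
We also use its standard versions for Hilbert space coefficients and for multiple
Rademacher sums. Rosenthal's inequality \cite{Ro} states that independent
$Z_i\ge0$ satisfy
\begin{equation}\label{ros}
\E\Big(\sum Z_i\Big)^b\lesssim\sum\E Z_i^b+\Big(\sum\E Z_i\Big)^b,\qquad b\ge1 .
\end{equation}
Put
\[
\nu_\gamma(s)=s^{1/2}\min(s,1)^{\gamma-1/2}.
\]
If $Z$ is a binomial or Poisson variable with mean $s$, then
\begin{equation}\label{count}
\norm{Z^{1/2}}_r\approx\nu_{1/r}(s),\qquad 0<r<\infty .
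\end{equation}
The upper bound follows from \eqref{ros} for $r\ge2$, and from Jensen's inequality
and $Z^{r/2}\le Z$ for $r\le2$. The lower bound follows from
$\mathbb P(Z\ge1)\ge1-e^{-s}$ and the Paley--Zygmund inequality.

For $0<r\le2$ let $\Phi_r(s)=\min(s^r,s^2)$. The next lemma is a form of the
results of \cite{Ro}.

\begin{lem}\label{orlicz}
Let $\xi_i$ be finitely many independent sign variables of densities $\rho_i$.
\begin{enumerate}
\item[(i)] If $0<r\le2$, then $\E|\sum d_i\xi_i|^r\le\sum\rho_i|d_i|^r$. If in
addition $\sum\rho_i\Phi_r(|d_i|)\lesssim1$, then $\norm{\sum d_i\xi_i}_r\lesssim1$.
\item[(ii)] If $1<r\le2$, $\norm g_r\le1$, and $b_i=\rho_i^{-1}\E(g\xi_i)$, then
$\sum\rho_i\Phi_r(|b_i|)\lesssim1$.
\end{enumerate}
\end{lem}

\begin{proof}
Conditioning on the $|\xi_i|$ gives
$\E|\sum d_i\xi_i|^r\le\E(\sum|d_i|^2\xi_i^2)^{r/2}\le\sum\rho_i|d_i|^r$. Use this
for the terms with $|d_i|>1$, and the $L^2$ norm for the others, to obtain (i).
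In (ii) let $J$ be the sum, and choose $d_i$ with $d_ib_i=\Phi_r(|b_i|)$, taking
$d_i=0$ if $b_i=0$. Both $|d_i|^2$ and $|d_i|^{r'}$ are at most $\Phi_r(|b_i|)$. By
\eqref{khin} and \eqref{ros}, $J=\E(g\sum d_i\xi_i)\lesssim J^{1/r'}+J^{1/2}$, so
$J\lesssim1$.
\end{proof}

Let $\Pi_\tau$ be the Poisson point process on $\R^n$ of intensity $1/\tau$. Define
\[
[g]_{r,\tau}=\Big(\E\Big(\sum_{x\in\Pi_\tau}|g(x)|^2\Big)^{r/2}\Big)^{1/r},
\]
and let $g^*$ denote the decreasing rearrangement of $g$.

\begin{lem}\label{poisson}
Let $0<r<\infty$ and $\lambda,\tau>0$.
\begin{enumerate}
\item[(i)] If $r\le s\le2$, then $[g]_{r,\tau}\le\tau^{-1/s}\norm g_s$.
\item[(ii)] If $\norm g_s\le\mu\lambda^{1/s}$ for $s=2$ and $s=r$, then
$[g]_{r,\tau}\lesssim\mu\,\nu_{1/r}(\lambda/\tau)$.
\item[(iii)] $[g]_{r,\tau}\gtrsim g^*(\lambda)\,\nu_{1/r}(\lambda/\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), $[g]_{r,\tau}^s\le[g]_{s,\tau}^s\le\E\sum|g(x)|^s=\tau^{-1}\norm g_s^s$.
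This gives (ii) for $r\le2$. For $r>2$ use
$[g]_{r,\tau}\lesssim\tau^{-1/r}\norm g_r+\tau^{-1/2}\norm g_2$, which follows from
\eqref{ros} by binomial approximation. For (iii), if $c<g^*(\lambda)$, then $|g|>c$
on a set of measure $\lambda$. Apply \eqref{count} to the number of points of
$\Pi_\tau$ in this set.
\end{proof}

Let $\mathcal S_0$ be the class of Schwartz functions whose Fourier transforms
have compact support in $\R^n\setminus\{0\}$. It is dense in every $H^r$, and the
norms of $T_\sigma$ are computed on it. Let $Sf=(\sum_k|\Delta_kf|^2)^{1/2}$ be a
smooth Littlewood--Paley square function, so that $\norm f_{H^r}\approx\norm{Sf}_r$
for $0<r<\infty$. For $f\in\mathcal S_0$ the function $Sf$ decays rapidly.

The Meyer wavelets $\psi_\iota$, attached to dyadic cubes $Q_\iota$, belong to
$\mathcal S_0$. The wavelet expansion of any $f\in\mathcal S_0$ converges in the
Schwartz topology and in every $H^r$. By Fatou's lemma it is therefore enough to
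estimate $T_\sigma$ on finite wavelet sums. We use the following standard
decomposition.

\begin{lem}\label{decomp}
A finite wavelet sum $f$ can be written as a finite sum $\sum_{k\in\Z}f_k$ with
$f_k\in\mathcal S_0$, in such a way that for some $\mu_k\ge0$ and all $0<r<\infty$,
\[
\norm{f_k}_{H^r}\lesssim\mu_k2^{k/r},\qquad
\sum_k2^k\mu_k^r\lesssim\norm f_{H^r}^r .
\]
\end{lem}

\begin{proof}
For $f=\sum c_\iota\psi_\iota$ let
$s=(\sum|c_\iota|^2|Q_\iota|^{-1}\chi_{Q_\iota})^{1/2}$. Then
$\norm f_{H^r}\approx\norm s_r$ \cite{FJW}. This remains true if each
$\chi_{Q_\iota}$ is replaced by the indicator of a subset of $Q_\iota$ of at least
half its measure \cite[Proposition 2.7]{FJ}. Put $\mu_k=s^*(2^k)$, which gives the
second inequality, and $O_k=\{s>\mu_k\}$, so that $|O_k|\le2^k$. Assign each $\iota$
with $c_\iota\ne0$ to the largest $k$ for which $|Q_\iota\cap O_k|\le|Q_\iota|/2$.
Let $f_k$ collect the terms assigned to $k$. Their cubes are more than half covered
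by $O_{k+1}$, so their union has measure at most $2^{k+2}$. Using the subsets
$Q_\iota\setminus O_k$, on which $s\le\mu_k$, gives the first inequality.
\end{proof}

We next record a transference lemma of the type found in \cite{Jo,FS}. For an
$m$-linear operator $T$ on any measure space, $\norm T_\alpha$ and
$\norm T_{\alpha,\mathrm w}$ denote its norms from
$L^{p_1}\times\cdots\times L^{p_m}$ to $L^p$ and $L^{p,\infty}$. They do not change
when the measure is multiplied by a constant.

\begin{lem}\label{transfer}
Let $T$ be a translation invariant $m$-linear operator on a finite cyclic group.
There is a trigonometric polynomial $\sigma$ on $\R^{mn}$ such that, for all
$\alpha\in I$,
\[
\norm T_\alpha\le\norm\sigma_\alpha\lesssim\norm T_\alpha,\qquad
\norm T_{\alpha,\mathrm w}\le\norm\sigma_{\alpha,\mathrm w}.
\]
The constant does not depend on the group.
\end{lem}

\begin{proof}
Write $T(f)(x)=\sum_{y\in\Z_D^m}\kappa(y)\prod f_j(x-y_j)$ and extend $\kappa$
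periodically. Fix $\eta\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\eta(s+k)=1$, and set
\[
T_\sigma(f)(x)=\sum_{y\in\Z^m}\kappa(y)\prod_{j=1}^m\eta(y_j/D)f_j(x-y_je_1).
\]
This operator acts separately on the cosets of $\Z e_1$, and on periodic sequences
it agrees with $T$. Truncating periodic step functions to long intervals gives
the two lower bounds.

For the upper bound, H\"older's inequality reduces matters to the operator on
$\Z$. Let $J$ be an interval of length $D$. On $J$ the output depends only on the
$f_j\chi_{3J}$. Expand $\eta(s)=\sum_kc_ke^{2\pi iks/4}$ on $[-2,2]$, with $c_k$
rapidly decreasing. On $J$ the output is then a sum, with coefficients
$c_{k_1}\cdots c_{k_m}$ and unimodular factors, of $T$ applied to the periodizations
of $e^{-2\pi ik_jz/(4D)}f_j(z)\chi_{3J}(z)$. Its $\ell^p(J)$ norm is therefore
$\lesssim\norm T_\alpha\prod\norm{f_j}_{\ell^{p_j}(3J)}$. Sum the $p$th powers over
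a partition of $\Z$ into such intervals and use H\"older's inequality.
\end{proof}

Finally, condensation of singularities turns unbounded ratios of norms into a
single symbol.

\begin{lem}\label{baire}
Let $E,F\subset I$ be countable, $E\neq\emptyset$. Suppose that for every finite
nonempty $E_0\subset E$ and every $\beta\in F$ the ratio
$\norm\sigma_\beta/\max_{\alpha\in E_0}\norm\sigma_\alpha$ is unbounded on
trigonometric polynomials. Then some continuous
$\sigma\in\bigcap_{\alpha\in E}\M(\alpha)$ has $\norm\sigma_\beta=\infty$ for all
$\beta\in F$. The same holds with $\norm\sigma_{\beta,\mathrm w}$ in place of
$\norm\sigma_\beta$.
\end{lem}

\begin{proof}
Give the continuous elements of $\bigcap_E\M(\alpha)$ the topology defined by
$\norm\sigma_{L^\infty}$ and the quasi-norms $\norm\sigma_\alpha$. By Fatou's lemma
this metrizable space is complete, and the sets $\{\norm\sigma_\beta\le k\}$ are
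closed. If one of them had an interior point, taking differences would give
$\norm\sigma_\beta\le C(\norm\sigma_{L^\infty}+\max_{E_0}\norm\sigma_\alpha)$ for
some finite nonempty $E_0$. Trigonometric polynomials belong to the space, and
testing on modulated indicators of large cubes shows that they satisfy
$\norm\sigma_{L^\infty}\le\norm\sigma_\alpha$. This contradicts the hypothesis.
Baire's theorem completes the proof, which is identical for weak norms.
\end{proof}

\section{The proof of the main results}\label{proofs}

\subsection{The estimate inside the polytope}

The first key lemma is the following. It is proved in Section \ref{keys}.

\begin{lem}\label{key1}
For $\alpha\in(0,\infty)^m$, $\tau>0$, and $f_1,\dots,f_m\in\mathcal S_0$,
\[
[T_\sigma(f_1,\dots,f_m)]_{p,\tau}\lesssim\norm\sigma_\alpha\prod_{j=1}^m[Sf_j]_{p_j,\tau},
\]
with a constant independent of $\tau$.
\end{lem}

We deduce from it a quantitative form of \eqref{mainest}.

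\begin{prop}\label{quant}
Let $E\subset(0,\infty)^m$ be finite, $\beta\in(0,\infty)^m$, and $\delta>0$.
Suppose that $\norm\sigma_\alpha\le A_\alpha<\infty$ for $\alpha\in E$ and that
\[
\min_{\alpha\in E}A_\alpha2^{-h(\alpha,v)}\le A\,2^{-\ell(\beta,v)-\delta|v|}
\qquad\text{for all }v\in\R^m .
\]
Then $\norm\sigma_\beta\le CA$, where $C$ depends only on $m,n,E,\beta,\delta$.
\end{prop}

\begin{proof}
Let $f_j$ be finite wavelet sums. Decompose $f_j=\sum_kf_{j,k}$ by Lemma
\ref{decomp}, with numbers $\mu_{j,k}$. The sequences $a_j(k)=2^{k\beta_j}\mu_{j,k}$
satisfy $\norm{a_j}_{\ell^{q_j}}\lesssim\norm{f_j}_{H^{q_j}}$. For $k\in\Z^m$ let
$g_k=T_\sigma(f_{1,k_1},\dots,f_{m,k_m})$.

Fix $u,t\in\R$ and $\alpha\in E$, and put $v_j=k_j-u$. Apply Lemma \ref{key1} with
$\tau=2^{u+t}$. Parts (ii) and (iii) of Lemma \ref{poisson} give
\[
g_k^*(2^u)\,\nu_{1/p}(2^{-t})\lesssim
A_\alpha\prod_{j=1}^m\mu_{j,k_j}\,\nu_{\alpha_j}(2^{v_j-t}).
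\]
We have
$\log_2\nu_\gamma(2^{s-t})=\frac s2-\gamma t-(\frac12-\gamma)\min(s,t)$. Since
$1/p=\sum_{j\ge1}\alpha_j=1-\alpha_0$, it follows that
\[
\log_2\frac{\prod_{j=1}^m\nu_{\alpha_j}(2^{v_j-t})}{\nu_{1/p}(2^{-t})}
=\frac12\sum_{j=1}^mv_j-\sum_{j=0}^m\Big(\frac12-\alpha_j\Big)\min(v_j,t).
\]
Choose $t$ and $\alpha$ optimally and use the hypothesis. We obtain
\begin{equation}\label{piece}
g_k^*(2^u)\lesssim A\,2^{-u/q}\prod_{j=1}^ma_j(k_j)2^{-\delta|k_j-u|}.
\end{equation}

It remains to sum over $k$. Define $\epsilon>0$ by $\epsilon(1/q+m\delta)=\delta/2$.
For $l\in\Z$ let $u_k=l-\epsilon\sum_j|k_j-l|$, so that $\sum_k2^{u_k}\le C_02^l$.
By \eqref{piece},
\[
T_\sigma(f_1,\dots,f_m)^*(C_02^l)\le\sum_kg_k^*(2^{u_k})
\lesssim A\,2^{-l/q}\prod_{j=1}^m\sum_{k_j\in\Z}a_j(k_j)2^{-\delta|k_j-l|/2}.
\]
The $j$th factor, as a sequence in $l$, has $\ell^{q_j}$ norm at most
$C\norm{a_j}_{\ell^{q_j}}$. Multiply by $2^{l/q}$, take the $\ell^q$ norm, and apply
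H\"older's inequality.
\end{proof}

Let $\beta$ be interior to $\widehat E$. For some $\delta>0$ and every $v$, the point
$\gamma$ with $\gamma_j=\beta_j-\delta\operatorname{sgn}v_j$ lies in $\widehat E$. Hence
\begin{equation}\label{interior}
\ell(\beta,v)+\delta|v|=\ell(\gamma,v)\le\max_{\alpha\in E}h(\alpha,v).
\end{equation}
Proposition \ref{quant} now gives \eqref{mainest}.

\subsection{Optimality of the polytope}

A \emph{model} consists of finitely many independent sign variables $\xi_{j,t}$,
where $0\le j\le m$ and $t$ ranges over a finite set depending on $j$, together
with numbers $w(t_0,\dots,t_m)$. For a finite set $X$, let $(\xi^x_{j,t})$, $x\in X$,
be independent copies of this family. On the underlying probability space define
\[
B_X(g_1,\dots,g_m)=\sum_{x\in X}\sum_{t_0,\dots,t_m}w(t_0,\dots,t_m)\,
\xi^x_{0,t_0}\prod_{j=1}^m\E\big(g_j\xi^x_{j,t_j}\big).
\]
Write $B$ for this operator when $X$ has one element, and put
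$\norm B^\sharp_\alpha=\sup_X\norm{B_X}_\alpha$. The second key lemma, also proved in
Section \ref{keys}, converts models into multipliers.

\begin{lem}\label{key2}
For every model there is a sequence of trigonometric polynomials $\sigma_N$ such
that, for every $\alpha\in I$,
\[
\norm B_\alpha\le\liminf_{N\to\infty}\norm{\sigma_N}_\alpha,\qquad
\limsup_{N\to\infty}\norm{\sigma_N}_\alpha\le C_\alpha\norm B^\sharp_\alpha .
\]
The first inequality also holds for the weak norms. The constant $C_\alpha$ does
not depend on the model.
\end{lem}

\begin{lem}\label{onescale}
For every $v\in\R^m$ there is a model such that, for all $\alpha,\beta\in I$,
\[
\norm B_{\beta,\mathrm w}\ge2^{\ell(\beta,v)},\qquad
\norm B^\sharp_\alpha\le C_\alpha(1+|v|)^m2^{h(\alpha,v)} .
\]
\end{lem}

\begin{proof}
Let $V=\max(v_0,\dots,v_m)$. For each $0\le j\le m$ take one variable $\xi_j$, of
density $\rho_j=2^{v_j-V}$, and let $w=2^{V(m-1)/2}\prod_{j=0}^m\rho_j^{-1/2}$.
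Testing on $g_j=\xi_j$ and using \eqref{sum} gives
\[
\norm B_{\beta,\mathrm w}\ge w\prod_{j=0}^m\rho_j^{1-\beta_j}=2^{\ell(\beta,v)}.
\]

For the upper bound, note that \eqref{khin} and \eqref{count} give
\begin{equation}\label{flat}
\Big\Vert\sum_{x\in Y}d_x\xi_j^x\Big\Vert_r\lesssim\nu_{1/r}(|Y|\rho_j)
\qquad\text{if }|d_x|\le1 .
\end{equation}
Let $\norm{g_j}_{p_j}\le1$ and $a_j(x)=\E(g_j\xi_j^x)$. By \eqref{flat} with $r=p_j'$,
the sum of any $M$ of the numbers $|a_j(x)|$ is $\lesssim\nu_{1-\alpha_j}(M\rho_j)$.
So the $M$th largest of them is $\lesssim M^{-1}\nu_{1-\alpha_j}(M\rho_j)$.

For each $j\ge1$ rank the elements of $X$ by decreasing $|a_j(x)|$. For
$M=1,2,4,\dots$ let $X_M$ be the set of $x$ whose smallest rank lies in $[M,2M)$.
These sets partition $X$, and $|X_M|\le mM$. By \eqref{flat} with $r=p$, the part of
$B_X(g_1,\dots,g_m)$ indexed by $X_M$ has $L^p$ norm at most a constant times
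\[
wM^{-m}\prod_{j=0}^m\nu_{1-\alpha_j}(M\rho_j)
=2^{\sum_{j=0}^m(1/2-\alpha_j)\min(v_j,t)},\qquad t=V-\log_2M .
\]
Each of these quantities is at most $2^{h(\alpha,v)}$. At most $1+|v|$ values of $M$
have $t\ge\min_jv_j$, and by \eqref{sum} the remaining terms decrease geometrically.
Sum their powers of order $\min(p,1)$ and use $1/p\le m$.
\end{proof}

Let $E\subset I$ be finite and $\beta\in I\setminus\widehat E$. Choose $v$ with
$\ell(\beta,v)>\max_Eh(\alpha,v)$. Both $\ell$ and $h$ are positively homogeneous in
$v$. Applying Lemmas \ref{onescale} and \ref{key2} to $kv$ and letting $k\to\infty$,
we find that
\begin{equation}\label{ratio}
\sup_\sigma\frac{\norm\sigma_{\beta,\mathrm w}}{\max_{\alpha\in E}\norm\sigma_\alpha}=\infty,
\end{equation}
where $\sigma$ ranges over trigonometric polynomials. Lemma \ref{baire} finishes the
proof of Theorem \ref{main}.

\subsection{The regions of boundedness}

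\begin{proof}[Proof of Theorem \ref{regions}]
Necessity follows from \eqref{mainest} and \eqref{box}. Conversely, suppose that
$\Omega$ satisfies the condition. Surrounding two points of $\Omega$ by small
simplices in $\Omega$ shows that $\Omega$ is convex. Thus it is the interior of its
closure.

Choose countable dense sets $E\subset\Omega$ and $F\subset I\setminus\overline\Omega$.
Every finite $E_0\subset E$ is contained in a finite $E_1\subset E$ whose convex hull
has interior points. The convex set $\widehat{E_1}$ is then the closure of its
interior, so $\widehat{E_0}\subset\widehat{E_1}\subset\overline\Omega$. By
\eqref{ratio} and Lemma \ref{baire}, some $\sigma$ is bounded at all points of $E$
and at no point of $F$.

Each point of $\Omega$ is interior to a simplex with vertices in $E$, so $\sigma$ is
bounded on $\Omega$ by \eqref{mainest}. An open subset of $I$ on which $\sigma$ is
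bounded misses $F$. It therefore lies in $\overline\Omega$, and hence in $\Omega$.
\end{proof}

\subsection{Inclusions between the spaces of multipliers}

\begin{lem}\label{point}
Let $E=\{\alpha\}$. If $\alpha_j\ge1/2$ for all $1\le j\le m$, then
$\widehat E=\prod_{j=1}^m[\frac12,\alpha_j]$. Otherwise $\widehat E=\{\alpha\}$.
\end{lem}

\begin{proof}
In the first case, \eqref{box} shows that $\widehat E$ lies in the box. For $\beta$
in the box, the choice $t=0$ gives
$h(\alpha,v)\ge\sum_{j\ge1}(\frac12-\alpha_j)\min(v_j,0)\ge\ell(\beta,v)$.

Now suppose $\alpha_k<1/2$ for some $k\ge1$, and let $\beta\in\widehat E$. By
\eqref{box}, $\beta_k=\alpha_k$ and $\beta_j\le\alpha_j$ for $1\le j\le m$. For $j\ne k$
take $v=e_j+\lambda e_k$ with $\lambda$ large. Comparing $t=0,1,\lambda$ shows that
$h(\alpha,v)=\ell(\alpha,v)$. Hence $\beta_j\ge\alpha_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inclusions}]
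Sufficiency of \eqref{incl} follows from Lemma \ref{point} and \eqref{mainest}.
Conversely, let $\alpha,\beta\in I$ be distinct, and suppose that \eqref{incl} fails.
If $\beta\notin\widehat{\{\alpha\}}$, Theorem \ref{main} gives
$\M(\alpha)\not\subset\M(\beta)$. So we may assume that $1/2\le\beta_j\le\alpha_j$ for
all $j\ge1$. After relabeling, we are in one of two cases:
\[
\text{(1)}\quad\beta_1=\tfrac12<\alpha_1;\qquad\qquad
\text{(2)}\quad\beta_1=\alpha_1\ \text{ and }\ \beta_2<\alpha_2 .
\]
By Lemmas \ref{key2} and \ref{baire}, it suffices to find models with
$\norm B^\sharp_\alpha\lesssim1$ and $\norm B_\beta$ arbitrarily large.

Let $K$ be a large integer. In case (1) put $L=1$, and in case (2) define $L$ by
$L^{\alpha_2-1/2}=K^{\alpha_1}$. Let $\rho_t=4^{-t}/L$ for $1\le t\le K$. Put $\rho_*=1$
in case (1) and $\rho_*=\rho_K$ in case (2). The model has one variable $\xi_1$ of
density $\rho_*$, variables $\xi_{2,t}$ of density $L\rho_t$, and variables $\xi_{j,t}$
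of density $\rho_t$ for $j=0$ and $j\ge3$. Its coefficients are defined by
\[
B_X(g_1,\dots,g_m)=\sum_{x\in X}\sum_{t=1}^K
\Big(\frac{\rho_*}{\rho_t}\Big)^{\beta_1}b_1(x)\,L^{1/2}\,
b_2(x,t)\cdots b_m(x,t)\,\xi^x_{0,t},
\]
where $b_1(x)=\E(g_1\xi_1^x)/\E\xi_1^2$ and $b_j(x,t)=\E(g_j\xi_{j,t}^x)/\E\xi_{j,t}^2$.

For the lower bound take
\[
g_1=\rho_*^{-\beta_1}\xi_1,\qquad g_2=\sum_t(L\rho_t)^{-\beta_2}\xi_{2,t},\qquad
g_j=\sum_t\rho_t^{-\beta_j}\xi_{j,t}\quad(j\ge3).
\]
Then $\norm{g_1}_{q_1}=1$, and $\norm{g_j}_{q_j}\le K^{\beta_j}$ for $j\ge2$ by Lemma
\ref{orlicz}(i). The output is $L^{1/2-\beta_2}\sum_t\rho_t^{-1/q}\xi_{0,t}$. With
probability at least $\rho_t/2$ the $t$th term is the only nonzero one. So the
output has $L^q$ norm $\gtrsim L^{1/2-\beta_2}K^{1/q}$, and
\[
\norm B_\beta\gtrsim K^{\beta_1}L^{1/2-\beta_2}.
\]
The right side is $K^{1/2}$ in case (1) and $L^{\alpha_2-\beta_2}$ in case (2). It
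tends to infinity with $K$.

For the upper bound let $1/r=\alpha_1+\alpha_2-\frac12$. Put $\Psi(s)=0$ for $s\le1$ and
\[
\Psi(s)=\max\big(s^r,\ L^{-p_1(\alpha_2-1/2)}s^{p_1}\big)\qquad\text{for }s>1 .
\]
We claim that for $s_1,\dots,s_m\ge0$,
\begin{equation}\label{young}
\Phi_p(L^{1/2}s_1\cdots s_m)\le Y:=\Psi(s_1)+L\Phi_{p_2}(s_2)+\sum_{j\ge3}\Phi_{p_j}(s_j).
\end{equation}
If $Y\le1$, then all $s_j\le1$ and $L^{1/2}s_2\le Y^{1/2}$, which suffices. If
$1<Y\le L$, then $s_1\le Y^{1/r}$ and $L^{1/2}s_2\le Y^{1/2}$. If $Y>L$, then
$s_1\le Y^{\alpha_1}L^{\alpha_2-1/2}$ and $s_2\le(Y/L)^{\alpha_2}$. In the last two
situations $L^{1/2}s_1s_2\le Y^{\alpha_1+\alpha_2}$ and $s_j\le Y^{\alpha_j}$ for
$j\ge3$, so the whole product is at most $Y^{1/p}$. This proves \eqref{young}.

Let $\norm{g_j}_{p_j}\le1$. By Lemma \ref{orlicz}(ii), the sums
\[
\sum_x\rho_*\Phi_{p_1}(|b_1(x)|),\qquad\sum_{x,t}L\rho_t\Phi_{p_2}(|b_2(x,t)|),\qquad
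\sum_{x,t}\rho_t\Phi_{p_j}(|b_j(x,t)|)\quad(j\ge3)
\]
are $\lesssim1$. In view of \eqref{young} and Lemma \ref{orlicz}(i), the bound
$\norm B^\sharp_\alpha\lesssim1$ follows once we show that, for $b=|b_1(x)|$,
\begin{equation}\label{psi}
\sum_{t=1}^K\rho_t\Psi\big((\rho_*/\rho_t)^{\beta_1}b\big)\lesssim\rho_*\Phi_{p_1}(b).
\end{equation}

In case (1) we have $b\le1$ and $\Psi(s)=s^{p_1}$ for $s>1$. Since $p_1<2$, the left
side of \eqref{psi} is
$b^{p_1}\sum_{\rho_t<b^2}\rho_t^{1-p_1/2}\lesssim b^2=\Phi_{p_1}(b)$.

In case (2) the left side vanishes unless $b>1$. For $b>1$ let
$\mu=\rho_*b^{p_1}=\rho_*\Phi_{p_1}(b)$. We have $L^{-p_1(\alpha_2-1/2)}=1/K$, and
$r\alpha_1<1$ because $\alpha_2>1/2$. So the left side is at most
\[
\sum_{\rho_t<\mu}\rho_t(\mu/\rho_t)^{r\alpha_1}+\sum_{t=1}^K\frac\mu K\lesssim\mu .
\]
This proves \eqref{psi} and the necessity of \eqref{incl}.

For the last assertion take $\beta=(\frac12,\dots,\frac12)$. The models of case (1) do
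not depend on $\alpha$, and the upper bound holds for every $\alpha\in(\frac12,1)^m$.
Apply Lemma \ref{baire} with $E$ the set of rational points of this cube and
$F=\{\beta\}$. Then use \eqref{mainest} to reach the other points of the cube.
\end{proof}

\section{Proofs of the key lemmas}\label{keys}

\begin{proof}[Proof of Lemma \ref{key1}]
Let $X\subset\R^n$ be finite. Put $F_j=\sum_{x\in X}\varepsilon_{j,x}f_j(\cdot-x)$, with
independent Rademacher variables $\varepsilon_{j,x}$, and let $g=T_\sigma(f_1,\dots,f_m)$.
In the expansion of $T_\sigma(F_1,\dots,F_m)$, the coefficient of
$\varepsilon_{1,x}\cdots\varepsilon_{m,x}$ is $g(\cdot-x)$. Apply the multiple Khintchine
inequality and keep only these coefficients. Together with H\"older's inequality
and the $\ell^2$-valued Khintchine inequality, this gives
\begin{align*}
\Big\Vert\Big(\sum_{x\in X}|g(\cdot-x)|^2\Big)^{1/2}\Big\Vert_p^p
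&\lesssim\E\norm{T_\sigma(F_1,\dots,F_m)}_p^p
\le\norm\sigma_\alpha^p\prod_{j=1}^m\big(\E\norm{F_j}_{H^{p_j}}^{p_j}\big)^{p/p_j}\\
&\lesssim\norm\sigma_\alpha^p\prod_{j=1}^m
\Big\Vert\Big(\sum_{x\in X}Sf_j(\cdot-x)^2\Big)^{1/2}\Big\Vert_{p_j}^p .
\end{align*}
Take $X=\Pi_\tau\cap Q_R$, where $Q_R=[-R,R]^n$, and take expectations. With
\[
A_r(u,R)=\frac1{|Q_R|}\int_{\R^n}[u\chi_{y-Q_R}]_{r,\tau}^r\,dy,
\]
another application of H\"older's inequality yields
\[
A_p(g,R)\lesssim\norm\sigma_\alpha^p\prod_{j=1}^mA_{p_j}(Sf_j,R)^{p/p_j}.
\]

For $y\in Q_{R/2}$ we have $y-Q_R\supset Q_{R/2}$. By monotone convergence,
$\liminf_{R\to\infty}A_p(g,R)\ge2^{-n}[g]_{p,\tau}^p$. In $A_{p_j}(Sf_j,R)$, the points
$y\in Q_{2R}$ contribute at most $2^n[Sf_j]_{p_j,\tau}^{p_j}$. The contribution of the
other points tends to zero, since $Sf_j$ decays rapidly and the moments of
$\#(\Pi_\tau\cap Q_R)$ grow polynomially in $R$. Let $R\to\infty$.
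\end{proof}

\begin{proof}[Proof of Lemma \ref{key2}]
By Lemma \ref{transfer}, it suffices to construct translation invariant operators
$T=T_N$ on finite cyclic groups with the stated bounds. In this proof $L^r$ norms
on finite sets are taken with normalized counting measure. The symbols $O(\cdot)$
and $o(\cdot)$ refer to $N\to\infty$. They may depend on the model and on the
exponents, whereas constants written $C_r$ or $C_\alpha$ do not depend on the model.

\smallskip
\emph{Step 1: the group.}
Choose a prime $N_0\in[(\log N)^4,2(\log N)^4]$ and distinct primes
$N_1,\dots,N_m\in[N,2^mN]$. Let $G=\prod_{j=0}^m\Z_{N_j}$. For each pair $(j,l)$ with
$1\le j\le m$ and $l\in\Z_{N_j}$, take a group of roots of unity of prime order, using
a new prime each time. Let $W$ be the product of these groups, with coordinates
$\omega_{j,l}$. All the primes are distinct, so $G\times W$ is cyclic.

The $\omega_{j,l}$ are independent, unimodular, and of mean zero. Symmetrization,
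Khintchine's inequality, and Minkowski's inequality give
\begin{equation}\label{chaos}
\Big\Vert\sum_{l_1,\dots,l_m}c_{l_1,\dots,l_m}\,\omega_{1,l_1}\cdots\omega_{m,l_m}\Big\Vert_{L^r(W)}
\le C_r\norm c_{\ell^2},\qquad0<r<\infty .
\end{equation}
The same estimate with one factor gives, by duality,
\begin{equation}\label{dualkhin}
\Big(\sum_l\Big|\avg_{\omega\in W}u(\omega)\overline{\omega_{j,l}}\Big|^2\Big)^{1/2}
\le C_s\norm u_{L^s(W)},\qquad1<s\le2 .
\end{equation}

For $z\in G$ define the \emph{slices}
\[
S_j(z)=\{z':z'_j=z_j\}\quad(1\le j\le m),\qquad
S_0(z)=\{z':z'_i=z_i\text{ for }1\le i\le m\}.
\]
A slice of type $0$ has $N_0$ elements. Since $m\ge2$, a slice of type $j\ge1$ has at
least $N$ elements.

\smallskip
\emph{Step 2: functions with almost independent translates.}
Index the independent copies of the model by $x\in G$. We claim that for large $N$
there are functions $\phi_{j,t}:G\to\{0,\pm1\}$ such that
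\begin{equation}\label{moments}
\Big|\avg_{z\in S}\prod_{i=1}^R\phi_{j,t_i}(z-x^{(i)})-\E\prod_{i=1}^R\xi^{x^{(i)}}_{j,t_i}\Big|
\le|S|^{-1/4}
\end{equation}
for all $0\le j\le m$, all slices $S$ of type $j$, all $R\le\log\log N$, and all
$x^{(i)}\in G$ and $t_i$, repetitions allowed.

Choose the values $\phi_{j,t}(z)$ independently, with the law of $\xi_{j,t}$. The first
term in \eqref{moments} then has the second as its expectation. It depends on at
most $R|S|$ of these values, and changing one of them changes it by at most $2R/|S|$.
The bounded differences inequality \cite{Mc} shows that \eqref{moments} fails with
probability at most $2\exp(-|S|^{1/2}/(2R^3))$. Here $|S|^{1/2}\ge(\log N)^2$, while
the number of conditions is $\exp(O(\log N\log\log N))$. The claim follows.

Fix such functions. Given a slice $S$ of type $j$ and coefficients $d=(d_{x,t})$, put
\[
U'=\sum_{x,t}d_{x,t}\phi_{j,t}(\cdot-x),\qquad U=\sum_{x,t}d_{x,t}\xi^x_{j,t}.
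\]
For each $0<r<\infty$ we have, uniformly in $S$ and $d$,
\begin{equation}\label{compare}
\avg_S|U'|^r=\E|U|^r+o(1)\qquad\text{if }\norm d_{\ell^2}\le1,\quad
\norm d_{\ell^1}\le(\log|S|)^{100}.
\end{equation}
Indeed, for fixed $k$ the moments of order $2k$ differ by at most
$|S|^{-1/4}\norm d_{\ell^1}^{2k}=o(1)$. Moreover $\E|U|^{2k}\le(Ck)^k$ by Khintchine's
inequality. Take any sequence of choices of $S$ and $d$ with $N\to\infty$, and pass to
a subsequence on which all moments of $|U|^2$ converge. The limiting moments are at
most $(Ck)^k$, so they determine a unique law. Both $|U|^2$ and $|U'|^2$ converge in
distribution to this law, and all their powers are uniformly integrable. This
proves \eqref{compare}.

\smallskip
\emph{Step 3: coefficients with respect to the translates.}
Let $S$ be a slice of type $j\ge1$ and let $1<r<\infty$. Given $u\in L^r(S\times W)$ and
unimodular functions $\theta_x$ on $W$, put
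\[
a(x,t)=\avg_{(z,\omega)\in S\times W}u(z,\omega)\theta_x(\omega)\phi_{j,t}(z-x),\qquad
|a(x)|=\max_t|a(x,t)| .
\]
We claim that for large $N$ the following hold.
\begin{enumerate}
\item[(a)] If $X\subset G$ and $|X|\le(\log N)^{100}$, there is a random variable $g$ with
$\norm g_r\le C_r\norm u_r$ and $a(x,t)=\E(g\xi^x_{j,t})$ for all $x\in X$ and all $t$.
Moreover $\sum_{x\in X}|a(x)|^2=O(\norm u_r^2)$.
\item[(b)] If $\epsilon\ge(\log N)^{-20}$, then $|a(x)|>\epsilon\norm u_r$ for only
$O(\epsilon^{-2})$ points $x\in G$.
\end{enumerate}

Let $d$ be supported on $x\in X$, with $\norm d_{\ell^2}=1$. Then
$\norm d_{\ell^1}=O((\log N)^{50})$. Also $\norm U_{r'}$ is bounded below by a positive
constant depending on the model, because $\norm U_2$ is bounded below and $\norm U_4$
is bounded above. For fixed $\omega$, apply \eqref{compare} to the coefficients
$d_{x,t}\theta_x(\omega)$, and remove the unimodular factors by \eqref{khin}. The error
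$o(1)$ can be absorbed, and H\"older's inequality gives
\[
\Big|\sum_{x,t}d_{x,t}a(x,t)\Big|\le C_r\norm u_r\Big\Vert\sum_{x,t}d_{x,t}\xi^x_{j,t}\Big\Vert_{r'} .
\]
The Hahn--Banach theorem provides $g$. The last norm is $O(\norm d_{\ell^2})$, which gives
the bound for the sum of squares. To obtain (b), apply that bound to the set in
question, or to $\lfloor(\log N)^{100}\rfloor$ of its points if it has more. The second
possibility is then excluded for large $N$.

\smallskip
\emph{Step 4: the operator.}
For functions $f_1,\dots,f_m$ on $G\times W$ define
\begin{align*}
a_j(x,t;z)&=\avg_{(z',\omega')\in S_j(z)\times W}
f_j(z',\omega')\,\overline{\omega'_{j,z_j-x_j}}\,\phi_{j,t}(z'-x),\\
d(x,t_0;z)&=\sum_{t_1,\dots,t_m}w(t_0,\dots,t_m)\prod_{j=1}^ma_j(x,t_j;z),
\end{align*}
and
\begin{equation}\label{defT}
T(f_1,\dots,f_m)(z,\omega)=\sum_{x\in G}\sum_t
d(x,t;z)\,\phi_{0,t}(z-x)\prod_{j=1}^m\omega_{j,z_j-x_j}.
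\end{equation}
If $f_j(z,\omega)$ is replaced by $f_j(z+y,\omega\zeta)$, then $a_j(x,t;z)$ is replaced by
$\zeta_{j,z_j-x_j}a_j(x+y,t;z+y)$. Changing the summation variable in \eqref{defT} to
$x+y$ shows that $T$ commutes with translations of $G\times W$.

\smallskip
\emph{Step 5: the upper bound.}
Fix $z_1,\dots,z_m$. This fixes all the slices $S_j=S_j(z)$. It also fixes $a_j$ and $d$,
which do not depend on $z_0$, so we drop $z$ from their notation. We shall prove that
\begin{equation}\label{slicebound}
\norm{T(f_1,\dots,f_m)}_{L^p(S_0\times W)}
\le\big(C_\alpha\norm B^\sharp_\alpha+o(1)\big)\prod_{j=1}^m\norm{f_j}_{L^{p_j}(S_j\times W)},
\end{equation}
uniformly in the $f_j$ and in $z_1,\dots,z_m$. Averaging the $p$th power over
$z_1,\dots,z_m$ and using H\"older's inequality then gives the upper bound of the lemma.
We may assume that the norms of the $f_j$ in \eqref{slicebound} are equal to $1$.

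Let $s=\min(2,p_1,\dots,p_m)>1$, and put
\[
u_{j,l}(z')=\avg_{\omega\in W}f_j(z',\omega)\overline{\omega_{j,z_j-l}},\qquad
A_j(l)=\norm{u_{j,l}}_{L^s(S_j)} .
\]
By Minkowski's inequality and \eqref{dualkhin},
\begin{equation}\label{Aj}
|a_j(x)|\le A_j(x_j),\qquad\sum_lA_j(l)^2=O(1).
\end{equation}
Define
\[
X=\{x:|a_2(x)|>N_0^{-4}\},\qquad Y=\{x:|a_1(x)|>N_0^{-2}A_1(x_1)\}.
\]
By (b), $|X|=O(N_0^8)=O((\log N)^{32})$. Applying (b) to $u=u_{1,l}$, with $r=s$ and
$\theta_x=1$, shows that for each $l$ the set $Y$ has $O(N_0^4)$ points with $x_1=l$.

We first discard the terms of \eqref{defT} with $x\notin X$. Fix $x_0$ and sum over
$x_1,\dots,x_m$, treating $x\notin Y$ and $x\in Y$ separately. By \eqref{Aj},
\[
\sum_{x\notin X}\prod_{j=1}^m|a_j(x)|^2
\le N_0^{-4}\prod_{j=1}^m\sum_lA_j(l)^2+O(N_0^{-8})\sum_{x\in Y}A_1(x_1)^2=O(N_0^{-4}).
\]
By \eqref{chaos}, for every $z_0$ these terms contribute $O(N_0^{-2})$ in
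$L^{\max(p,1)}(W)$. Summing over the $N_0$ values of $x_0$ gives a total contribution
$O(N_0^{-1})$.

For the terms with $x\in X$, part (a) provides $g_j$ with $\norm{g_j}_{p_j}\le C_\alpha$
such that
\[
\sum_{x\in X}\sum_td(x,t)\,\xi^x_{0,t}=B_X(g_1,\dots,g_m).
\]
Since $m\ge2$, part (a) and the Cauchy--Schwarz inequality also give
$\sum_{x\in X}\sum_t|d(x,t)|=O(1)$. For each $\omega$ we may therefore apply
\eqref{compare} on $S_0$, after dividing the coefficients by a constant. Removing the
unimodular factors by \eqref{khin}, we get
\[
\avg_{z\in S_0}\Big|\sum_{x\in X}\sum_td(x,t)\phi_{0,t}(z-x)\prod_{j=1}^m\omega_{j,z_j-x_j}\Big|^p
\le C_\alpha\norm{B_X(g_1,\dots,g_m)}_p^p+o(1).
\]
Averaging in $\omega$ proves \eqref{slicebound}.

\smallskip
\emph{Step 6: the lower bound.}
Fix test functions $g_j$ for $B$. After taking conditional expectations we may assume
that $g_j=P_j((\xi_{j,t})_t)$. The $\xi_{j,t}$ take finitely many values, so $P_j$ can be
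chosen to be a polynomial. The error terms below may depend on the $P_j$. Put
\[
f_j(z,\omega)=\omega_{j,z_j}\,P_j\big((\phi_{j,t}(z))_t\big).
\]
By orthogonality on $W$, $a_j(x,t;z)=0$ unless $x_j=0$. Thus only the $N_0$ points
$x=(x_0,0,\dots,0)$ contribute to \eqref{defT}. For these points \eqref{moments} shows
that $a_j(x,t;z)$ equals $\E(g_j\xi_{j,t})+O(N^{-1/4})$ if $x=0$, and is $O(N^{-1/4})$
otherwise. Hence, uniformly in $(z,\omega)$,
\[
|T(f_1,\dots,f_m)(z,\omega)|=\Big|\sum_{t_0,\dots,t_m}w(t_0,\dots,t_m)\,\phi_{0,t_0}(z)
\prod_{j=1}^m\E(g_j\xi_{j,t_j})\Big|+O(N_0N^{-1/4}).
\]
By \eqref{moments}, the distribution of $(\phi_{j,t})_t$ on $G$ converges to that of
$(\xi_{j,t})_t$ for each $j$. So the uniformly bounded functions $|f_j|$ and
$|T(f_1,\dots,f_m)|$ converge in distribution to $|g_j|$ and $|B(g_1,\dots,g_m)|$. The
lower bound follows, for both the strong and the weak norms.
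\end{proof}

\section{Weak type estimates and critical indices}\label{last}

By Theorem \ref{inclusions}, the inclusion $\M_p\subset\M_2$ has no multilinear analogue
in the strong sense. It does have one in the weak sense.

\begin{thm}\label{weak}
If $0<p_j\le q_j\le2$ for all $j$, then
$\norm\sigma_{\beta,\mathrm w}\lesssim\norm\sigma_\alpha$. In particular, every
$\sigma\in\M(\alpha)$ then gives a bounded operator from $L^2\times\cdots\times L^2$ to
$L^{2/m,\infty}$. Conversely, suppose that $\alpha,\beta\in I$ are distinct and that
$\norm\sigma_{\beta,\mathrm w}<\infty$ for all $\sigma\in\M(\alpha)$. Then
$p_j\le q_j\le2$ for all $j$.
\end{thm}

\begin{proof}
Lemma \ref{key1} and parts (iii) and (i) of Lemma \ref{poisson} give, for every $\tau>0$,
\[
T_\sigma(f_1,\dots,f_m)^*(\tau)\lesssim\norm\sigma_\alpha\prod_{j=1}^m[Sf_j]_{p_j,\tau}
\lesssim\tau^{-1/q}\norm\sigma_\alpha\prod_{j=1}^m\norm{f_j}_{H^{q_j}} .
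\]
The converse follows from Theorem \ref{main} and Lemma \ref{point}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indices}]
Let $\varphi$ be a critical index. We prove \eqref{subgrad} assuming only that
$\varphi<\infty$ on $I$ and $\varphi(\beta)>-\infty$. For $\alpha\in I$, real
$b>\varphi(\alpha)$, and $\delta>0$, consider the closed set
\[
V(\alpha,b,\delta)=\{v:\ b-h(\alpha,v)+\ell(\beta,v)+\delta|v|\ge\varphi(\beta)-\delta\}.
\]
Suppose that finitely many of these sets had empty intersection. We may take them
to be $V(\alpha,b_\alpha,\delta)$, $\alpha\in E$, with a common $\delta$. By homogeneity in
$v$, Proposition \ref{quant} would apply to every $\sigma\in\Sigma_k$ for large $k$, with
$A_\alpha=2^{kb_\alpha}$ and $A=2^{k(\varphi(\beta)-\delta)}$. This would give
$\varphi(\beta)\le\varphi(\beta)-\delta$. So the family has the finite intersection property.

Now let $E$ be the set of vertices of a simplex in $I$ with $\beta$ in its interior. For
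small $\delta$, the set $\bigcap_{\alpha\in E}V(\alpha,b_\alpha,\delta)$ is compact by
\eqref{interior}. Therefore all the sets $V(\alpha,b,\delta)$ have a common point $v$, and
this point satisfies \eqref{subgrad}. In particular $\varphi$ is finite on all of $I$.
Since $h\ge\ell$, condition \eqref{subgrad} provides an affine supporting function at
every point. It thus implies convexity and continuity.

Conversely, let $\varphi$ satisfy the condition of the theorem. Choose a dense sequence
$\beta^i$ in $I$, with corresponding vectors $v^i$. Choose integers $i(k)$ that take each
positive value infinitely often and satisfy $|v^{i(k)}|\le k$ for large $k$. For
$i=i(k)$, take the model of Lemma \ref{onescale} for the vector $kv^i$, and multiply it by
$2^{k(\varphi(\beta^i)-\ell(\beta^i,v^i))}$. By \eqref{subgrad} and Lemma \ref{key2}, for large
$k$ there is a trigonometric polynomial $\sigma_k$ with
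\[
\norm{\sigma_k}_{\beta^{i}}\ge\tfrac12\,2^{k\varphi(\beta^{i})},\qquad
\norm{\sigma_k}_\alpha\le C_\alpha k^{2m}2^{k\varphi(\alpha)}\quad
\text{for }\alpha\in\{\beta^1,\dots,\beta^k\}.
\]
The critical index $\widetilde\varphi$ of the sets $\Sigma_k=\{\sigma_k\}$ therefore agrees
with $\varphi$ at every $\beta^i$. By \eqref{mainest}, $\widetilde\varphi<\infty$ on $I$. By the
first part of the proof, $\widetilde\varphi$ is finite and continuous. As $\varphi$ is also
continuous, $\widetilde\varphi=\varphi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} O. Blasco, \emph{Notes on the spaces of bilinear multipliers},
Rev. Un. Mat. Argentina \textbf{50} (2009).

\bibitem{CT} A. P. Calder\'on and A. Torchinsky, \emph{Parabolic maximal functions
associated with a distribution, II}, Adv. Math. \textbf{24} (1977), 101--171.

\bibitem{CYYZ} M. Cao, D. Yang, W. Yuan, and Y. Zhao, \emph{The bilinear Hilbert
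transform in the full H\"older range}, arXiv:2612.20981.

\bibitem{CM} R. R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs
pseudo-diff\'erentiels}, Ast\'erisque \textbf{57} (1978).

\bibitem{CF} M. G. Cowling and J. J. F. Fournier, \emph{Inclusions and noninclusion of
spaces of convolution operators}, Trans. Amer. Math. Soc. \textbf{221} (1976), 59--95.

\bibitem{DP} F. Di Plinio, \emph{The critical line for modulation invariant bilinear
multipliers}, arXiv:2611.02768.

\bibitem{FS} D. Fan and S. Sato, \emph{Transference on certain multilinear multiplier
operators}, J. Aust. Math. Soc. \textbf{70} (2001), 37--55.

\bibitem{FJ} M. Frazier and B. Jawerth, \emph{A discrete transform and decompositions
of distribution spaces}, J. Funct. Anal. \textbf{93} (1990), 34--170.

\bibitem{FJW} M. Frazier, B. Jawerth, and G. Weiss, \emph{Littlewood--Paley theory and
the study of function spaces}, CBMS Regional Conf. Ser. in Math. 79, Amer. Math. Soc., 1991.

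\bibitem{GG} X. Gao and L. Grafakos, \emph{A.e. convergence versus boundedness},
arXiv:2602.16654.

\bibitem{Gr} L. Grafakos, \emph{Modern Fourier analysis}, 3rd ed., Springer, 2014.

\bibitem{GK1} L. Grafakos and N. Kalton, \emph{Some remarks on multilinear maps and
interpolation}, Math. Ann. \textbf{319} (2001), 151--180.

\bibitem{GK2} L. Grafakos and N. Kalton, \emph{The Marcinkiewicz multiplier condition
for bilinear operators}, Studia Math. \textbf{146} (2001), 115--156.

\bibitem{GM} L. Grafakos and J. M. Martell, \emph{Extrapolation of weighted norm
inequalities for multivariable operators and applications}, J. Geom. Anal.
\textbf{14} (2004), 19--46.

\bibitem{GMNT} L. Grafakos, A. Miyachi, H. V. Nguyen, and N. Tomita, \emph{Multilinear
Fourier multipliers with minimal Sobolev regularity, II}, J. Math. Soc. Japan
\textbf{69} (2017), 529--562; arXiv:1504.06916.

\bibitem{GT} L. Grafakos and R. H. Torres, \emph{Multilinear Calder\'on--Zygmund
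theory}, Adv. Math. \textbf{165} (2002), 124--164.

\bibitem{He} C. Herz, \emph{The theory of $p$-spaces with an application to convolution
operators}, Trans. Amer. Math. Soc. \textbf{154} (1971), 69--82.

\bibitem{Ho} L. H\"ormander, \emph{Estimates for translation invariant operators in
$L^p$ spaces}, Acta Math. \textbf{104} (1960), 93--140.

\bibitem{Ja} S. Janson, \emph{On interpolation of multi-linear operators}, Function
spaces and applications (Lund, 1986), Lecture Notes in Math. 1302, Springer, 1988, 290--302.

\bibitem{Jo} M. Jodeit, \emph{Restrictions and extensions of Fourier multipliers},
Studia Math. \textbf{34} (1970), 215--226.

\bibitem{KS} C. E. Kenig and E. M. Stein, \emph{Multilinear estimates and fractional
integration}, Math. Res. Lett. \textbf{6} (1999), 1--15.

\bibitem{LT} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math.
\textbf{149} (1999), 475--496.

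\bibitem{LH} J. Lee, Y. Heo, S. Hong, J. B. Lee, B. J. Park, Y. Park, and C. W. Yang,
\emph{The H\"ormander multiplier theorem for $n$-linear operators}, Math. Ann.
\textbf{381} (2021), 499--555.

\bibitem{Mc} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in
combinatorics 1989, Cambridge Univ. Press, 1989, 148--188.

\bibitem{MT} A. Miyachi and N. Tomita, \emph{Minimal smoothness conditions for bilinear
Fourier multipliers}, Rev. Mat. Iberoam. \textbf{29} (2013), 495--530.

\bibitem{MTT} C. Muscalu, T. Tao, and C. Thiele, \emph{Multi-linear operators given by
singular multipliers}, J. Amer. Math. Soc. \textbf{15} (2002), 469--496.

\bibitem{Ro} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by
sequences of independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.

\bibitem{St} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math.
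\textbf{74} (1961), 140--170.

\bibitem{Ta} T. Tao, \emph{A converse extrapolation theorem for translation-invariant
operators}, J. Funct. Anal. \textbf{180} (2001), 1--10.

\bibitem{To} N. Tomita, \emph{A H\"ormander type multiplier theorem for multilinear
operators}, J. Funct. Anal. \textbf{259} (2010), 2028--2044.

\end{thebibliography}

\end{document}
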